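\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\CN}{\mathbb{C}}
\newcommand{\Pone}{{\mathbb{P}^1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mc}{\mathcal}
\newcommand{\Bun}{\operatorname{Bun}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\| #1\|}
\newcommand{\db}{\bar\partial}
\newcommand{\bh}{\beta_{\mathrm{hyp}}}

\newtheorem{thr}{Theorem}[section]
\newtheorem{lem}[thr]{Lemma}
\newtheorem{cor}[thr]{Corollary}
\newtheorem{prop}[thr]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thr]{Definition}
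\theoremstyle{remark}
\newtheorem{rem}[thr]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{The multiplication kernel of the analytic Langlands correspondence for $\PGL_2(\CN)$ in arbitrary genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A multiplication kernel expresses the product of two values of a Hecke eigenfunction as an integral of the same eigenfunction. Kontsevich found such a kernel for $\PGL_2$ on $\Pone$ with four parabolic points. Gaiotto and Witten proposed a candidate for any complex curve: the inverse absolute value of the theta function of a tensor product of three bundles. We prove that it is a multiplication kernel in every genus and for any number of parabolic points, leaving aside three cases of dimension at most two. It defines a bounded, commutative and associative product on $L^2(\Bun_G)$. We compute its spectral expansion, in which a determinant plays the role of the adjoint $L$-value. As a consequence, all normalized eigenfunctions are bounded pointwise by the one attached to the hyperbolic metric.
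\end{abstract}

\section{Introduction}
The analytic Langlands correspondence of \cite{EFK1}, \cite{EFK2}, \cite{EFK3}, \cite{EFK4} concerns commuting Hecke operators on a space of half-densities on the moduli space of bundles. A normalized basis of eigenfunctions makes this space a commutative algebra. The problem of writing down its structure constants, called the \emph{multiplication kernel}, goes back to Kontsevich \cite{Ko}, who solved it for $\Pone$ with four parabolic points. It is posed in general in \cite{KO}. For $\PGL_2$, Gaiotto and Witten \cite[Section 9.2]{GW} proposed a kernel on any curve and gave a physical argument that it intertwines the Hecke operators in its three variables. Gaiotto \cite{Ga} made it explicit in genus zero and argued that it is associative. Klyuev and Raman \cite{KR} proved that in genus zero it intertwines the Gaudin operators. On a genus one curve with one parabolic point it reduces to the kernel of the Hecke operator computed in \cite{Kl}. We know of no proof of the product formula when the moduli space has dimension greater than one. Our goal is to give one.

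Let $X$ be a smooth connected projective curve of genus $g$ over $\CN$ with canonical bundle $\omega$ and marked points $S=\{t_1,\dots,t_N\}$. Put
\[C=\omega(S),\qquad \gamma=2g-2+N,\qquad d=3g-3+N.\]
Throughout the paper we assume that
\[g\ge 2,\qquad\text{or}\quad g=1,\ N\ge 3,\qquad\text{or}\quad g=0,\ N\ge 5.\]
Among the cases with $d>0$ this omits $(g,N)=(0,4),(1,1),(1,2)$. Let $M$ be the moduli space of stable parabolic $\PGL_2$-bundles without automorphisms, and let $\mc H=L^2(M)$ be the Hilbert space of real half-densities. The Hecke operators $H_x$, $x\in X\setminus S$, form an operator-valued section of $\abs{C}^{-1}$.

If $\det E\otimes\det F\otimes\det G\cong\omega$, the bundle $E\otimes F\otimes G$ has Euler characteristic zero. After a modification at $S$, its theta function $\theta(E,F,G)$ is an anticanonical section in each variable. The kernel of Gaiotto and Witten is the symmetric half-density
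\begin{equation}\label{EqKernel}
K(E,F,G)=\sum\frac{1}{\abs{\theta(E,F,G)}}
\end{equation}
on $M^3$, where the sum is over the lifts of three $\PGL_2$-bundles to such a triple.

Fix a basis $q_1,\dots,q_d$ of $H^0(\omega\otimes C)$. For a section $\beta$ of $\abs C^{-1}$ put
\[L(\beta)=\det\Big(\int_X\beta^2q_i\overline{q_j}\Big)_{i,j=1}^d.\]
Let $\bh$ be the positive section for which $4\bh^{-2}\abs{dz}^2$ is the complete metric of curvature $-1$ on $X\setminus S$.

\begin{thr}\label{ThrMain}
With a suitable normalization of $K$ and $H_x$, the space $\mc H$ has an orthogonal basis $\psi_0,\psi_1,\dots$ such that $H_x\psi_k=\beta_k(x)\psi_k$, the $\beta_k$ are pairwise distinct, and the following holds.
\begin{enumerate}
\item The integral operator $\Theta\colon L^2(M)\to L^2(M\times M)$ with kernel $K$ is bounded, and for every $k$
\begin{equation}\label{EqProduct}
\psi_k(E)\,\psi_k(F)=\int_MK(E,F,G)\,\psi_k(G)\quad\text{almost everywhere.}
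\end{equation}
\item We have $\norm{\psi_k}^2=L(\beta_k)$ and
\begin{equation}\label{EqExpansion}
K(E,F,G)=\sum_k\frac{\psi_k(E)\psi_k(F)\psi_k(G)}{L(\beta_k)},
\end{equation}
in the sense that the two sides agree on $f_1\otimes f_2\otimes f_3$ for all $f_i\in\mc H$. In particular, $\Theta H_x=(H_x\otimes 1)\Theta=(1\otimes H_x)\Theta$.
\item The product $f*h=\Theta^*(f\otimes h)$ on $\mc H$ is commutative and associative. The integral $\int_MK(E_1,E_2,G)K(G,E_3,E_4)$ over $G$ is finite almost everywhere and symmetric in $E_1,\dots,E_4$.
\item We have $\beta_0=\bh$, $\psi_0>0$, and $\abs{\psi_k}\le\psi_0$ almost everywhere for all $k$. For almost every $G$ the operator $K_G$ with kernel $K(\cdot,\cdot,G)$ is bounded, and its eigenvalues are the numbers $\psi_k(G)$.
\end{enumerate}
\end{thr}

The intertwining property alone would allow arbitrary coefficients in \eqref{EqExpansion}, including zero ones. The theorem determines them. In classical language $\Theta$ is the theta lift from $\mathrm{SL}_2$ to $\mathrm{SO}_4$, and part 2 is its inner product formula, with $L(\beta)$ in place of $L(1,\mathrm{Ad})$. Each $\beta_k$ defines an oper on $X\setminus S$ with real monodromy (Remark~\ref{RemOper}). We do not address which opers occur, nor other local fields.

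The proof goes as follows. In Section 2 we define $K$ and show that the same determinant lines define a Hecke operator $H_D$ for every effective divisor $D$. In Section 3 we prove the bound $\norm{H_x}\le\bh(x)$, which controls all the integrals that follow.

Section 4 contains the main computation. When $G$ is an extension of line bundles with class $\xi$, the kernel $K_G$ is a Gaussian integral over maps $\varphi\colon E\to F$. Grouping the maps according to $s=\det\varphi$ gives
\[K_G=T\int H_{\dv s}\,e^{i\re\langle\xi,s\rangle}\,ds,\]
where $T$ is an involution coming from the marked points. Thus $K_G$ is built from Hecke operators.

In Section 5 we play this formula against the symmetry of $K$. The eigenvalue of $K_G$, as a function of $G$, turns out to be the eigenfunction itself, and the Plancherel theorem in $\xi$ computes its norm. We do not assume any of the conjectures of \cite{EFK2}: the facts about the Hecke spectrum that we need are proved along the way.

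\subsection{Acknowledgments}
The kernel is due to Gaiotto and Witten. Gaussian integrals for it, in other variables, appear in \cite{Ga} and \cite{KR}. Theorem~\ref{ThrFourier} is modeled on the Fourier expansion of Shimizu's theta series \cite{Sh}. Recovering an eigenfunction from its eigenvalue by a Fourier transform is the idea of Drinfeld \cite{Dr} and Sklyanin \cite{Sk}. The unitarity of this transform in genus zero is used in \cite{AT}. Section 3 combines Harish-Chandra's limit formula with Ahlfors' proof of the Schwarz lemma \cite{Ah}.

\section{Main definitions}
A parabolic bundle is a rank two bundle $E$ with lines $l_i\subset E_{t_i}$. Maps of parabolic bundles are required to send lines to lines. We write $\sHom(E,F)$ for the sheaf of such maps and $\ad E$ for the traceless part of $\sHom(E,E)$. Let $\Bun$ be the stack of parabolic bundles modulo tensoring with line bundles. It is smooth of dimension $d$ and has two components, labeled by the parity of the degree. Accordingly $M=M_0\sqcup M_1$ and $\mc H=\mc H_0\oplus\mc H_1$.

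For a line subbundle $L\subset E$ containing $k(L)$ of the lines $l_i$, put
\[\sigma(L)=\deg E-2\deg L-k(L)+N/2.\]
The bundle is stable if $\sigma(L)>0$ for all $L$. Stable bundles form a Hausdorff orbifold. By Riemann--Roch, the stack of pairs $(E,L)$ of a given type has dimension $d+\sigma(L)-\gamma/2$. So on a dense open set $M'\subset M$ we have $\sigma(L)\ge\gamma/2$, with equality for finitely many $L$ only. In particular, $\sigma>1$ on $M'$, unless $(g,N)=(2,0)$ and the degree is odd.

Let $E^\flat\subset E$ be the sheaf of sections with values in the lines $l_i$. Then $\sigma(L)$ is the average of $\deg E-2\deg L$ and $\deg E^\flat-2\deg(L\cap E^\flat)$. Applying the usual degree inequalities to $E\to F$ and $E^\flat\to F^\flat$, we get two facts about a map $\varphi\colon E\to F$.
\begin{itemize}
\item[(a)] If $\varphi$ is injective and $\deg F=\deg E+1$, it changes $\sigma$ of a line subbundle by at most $1$.
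\item[(b)] Call $\varphi$ \emph{degenerate} if $\varphi\neq0$ and $\det\varphi=0$. In this case its kernel $L_1$ and saturated image $L_2$ satisfy $\sigma(L_1)+\sigma(L_2)\le\deg F-\deg E$.
\end{itemize}

We write $\lambda(\mc V)=\det H^0(\mc V)\otimes\det H^1(\mc V)^{-1}$. We omit tensor signs between lines, and we drop lines that are constant in the family. The canonical bundle of $\Bun$ has fiber $\mc K_E=\lambda(\ad E)$, and half-densities are sections of $\abs{\mc K}$. The letter $c$ stands for various positive constants.

The notation $\mc L\approx\mc L'$ means an isomorphism between some positive tensor powers. It identifies $\abs{\mc L}$ with $\abs{\mc L'}$. Regular functions on $\Bun$ are locally constant, because two points of a component are joined by a chain of projective lines. The same follows for a smooth stack that is proper over a power of $\Bun$. On such a stack the identification $\abs{\mc L}=\abs{\mc L'}$ is therefore unique up to a constant on each component. We refer to this as \emph{rigidity}.

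Let $\mc T$ be the stack of triples $(E_1,E_2,E_3)$ with an isomorphism $\bigotimes_j\det E_j\cong\omega$, modulo $E_j\mapsto E_j\otimes L_j$ with $L_1L_2L_3=\mc O$. Up to the automorphism $-1$, it is an \'etale cover of degree $2^{2g}$ of the four components of $\Bun^3$ with even total degree. It has four components, each the image of a product of three stacks of bundles with fixed determinant.

The bundle $W^0=E_1\otimes E_2\otimes E_3$ has a symplectic form with values in $\omega$. Near $t_i$ choose a coordinate $z$ and frames $u_j,v_j$ of $E_j$ with $v_j(t_i)$ in the parabolic line. Define $W$ by replacing, in the product frame of $W^0$,
\[v_1v_2v_3\ \text{ by }\ z^{-1}v_1v_2v_3,\qquad u_1u_2u_3\ \text{ by }\ z\,u_1u_2u_3.\]
The result is invariant under $u_j\mapsto u_j+av_j$ and $v_j\mapsto v_j+zbu_j$, so it does not depend on the frames. The symplectic form is perfect on $W$, hence $\chi(W)=0$. Let $\theta$ be the canonical section of $\lambda(W)^{-1}$. It vanishes exactly where $H^0(W)\neq0$.

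\begin{prop}\label{PropTheta}
On $\mc T$ we have $\lambda(W)\approx\mc K_{E_1}\mc K_{E_2}\mc K_{E_3}$. The section $\theta$ is not identically zero on any component.
\end{prop}
\begin{proof}
First let $N=0$, and put $\delta_j=c_1(E_j)^2/4-c_2(E_j)$. Then
\[\operatorname{ch}W=e^{c_1(\omega)/2}\big(8+4(\delta_1+\delta_2+\delta_3)+\cdots\big),\qquad \operatorname{ch}\ad E_j=3+4\delta_j+\cdots.\]
By Grothendieck--Riemann--Roch for quotient stacks \cite{EG}, the two line bundles have the same class in $\Pic\otimes\mathbb Q$. (We apply it on an open substack of finite type whose complement has codimension at least two.) A marked point with lines $l^{(j)}\subset E_{j,t}$ multiplies $\lambda(W)$ by $(l^{(1)}l^{(2)}l^{(3)})^2$. It multiplies $\mc K_{E_j}$ by $(l^{(j)})^2(\det E_{j,t})^{-1}$. Since $\bigotimes\det E_{j,t}=\omega_t$ is constant, the first claim follows.

Suppose that $\theta=0$ on a component. Take a point of it where $h^0(W)$ is minimal and all $E_j\in M'$, and let $0\ne w\in H^0(W)$. Then $w$ extends to all first order deformations, so the cup product of $w$ with $H^1(\ad E_j)$ is zero. By Serre duality the section $Y\mapsto\langle Yw,w\rangle$ of $(\ad E_j)^*\otimes\omega$ vanishes.

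At the generic point of $X$ this says that the pencil of $2\times2$ matrices obtained by contracting $w$ in the $j$-th factor consists of singular matrices. Such a pencil has a common kernel or a common image. Using this for all $j$, we see that $w$ is decomposable: it is a rational section of $L_1L_2L_3$ for some line subbundles $L_j\subset E_j$.

Let $n_r$ be the number of marked points at which exactly $r$ of the $L_j$ contain the parabolic line. The saturation of $L_1L_2L_3$ in $W$ has degree $\sum\deg L_j+n_3-n_0$. As $2\deg L_j\le\deg E_j-k(L_j)-(g-1)$, this degree is at most
\[-\frac{g-1}{2}-\frac{3n_3+2n_2+n_1}{2}+n_3-n_0\le-\frac{g-1+N}{2}<0.\]
This contradicts $w\neq0$.
\end{proof}

\begin{defn}
The half-density $K$ is given by \eqref{EqKernel}, with the sum over the fiber of $\mc T\to\Bun^3$. It is zero on the components of odd total degree. We choose the identification in Proposition~\ref{PropTheta} to be invariant under permutations. This leaves two positive constants, for the parities $(0,0,0)$ and $(0,1,1)$, which will be fixed later.
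\end{defn}

\begin{rem}
The following formulas are not used below. If $W^0$ has no cohomology, a section of $W$ is determined by its polar parts, which must satisfy $N$ linear equations with a matrix $(A_{ik})$. For trivial bundles on $\Pone$ with lines $y_{j,i}$ we get $A_{ii}=0$ and $A_{ik}=\prod_j(y_{j,i}-y_{j,k})/(t_i-t_k)$, which is Gaiotto's matrix. In genus one take $E_j=\mc L_{p_j}\oplus\mc L_{-p_j}$ with lines $(y_{j,i}:1)$, as in \cite{Kl}. For $i\ne k$ we get
\[A_{ik}=\sum_{\eps\in\{\pm1\}^3}\eps_1\eps_2\eps_3\,\frac{\vartheta'(0)\,\vartheta(t_i-t_k-\eps\cdot p)}{\vartheta(t_i-t_k)\,\vartheta(-\eps\cdot p)}\prod_{j=1}^3y_{j,i}^{(1-\eps_j)/2}y_{j,k}^{(1+\eps_j)/2}.\]
For $i=k$ the fraction is replaced by its constant term $-(\log\vartheta)'(\eps\cdot p)$.
\end{rem}

We now describe $W$ when the third bundle is an extension. For a line bundle $A$ put
\[B=A\otimes C,\qquad V=H^0(B).\]
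An element $\xi\in V^*=H^1(A^{-1}(-S))$ defines a parabolic bundle $G_\xi$. It is an extension of $A$ by $\mc O$, and its lines are transversal to $\mc O$. The sheaf $\ad G_\xi$ is filtered with quotients $A^{-1}(-S)$, $\mc O$, $A$. By Serre duality,
\begin{equation}\label{EqKG}
\mc K_{G_\xi}=\lambda(A)\lambda(B).
\end{equation}

Let $T$ be the composition of the Hecke modifications along $l_i$ at all marked points. Near $t_i$ the bundle $T(E)$ has the frame $z^{-1}v,u$, and $u$ spans its parabolic line. This is an involution of $\Bun$, and it defines an orthogonal involution $T$ of $\mc H$.

\begin{lem}\label{LemFiltration}
Let $(E,E',G_\xi)\in\mc T$. Put $F=T(E')\otimes\det E\otimes A$ and $U=\sHom(E,F)$. Then $\det F=\det E\otimes B$, and there is an exact sequence
\[0\to U^*\otimes\omega\to W\to U\to0.\]
If $H^1(U)=0$, then up to a numerical factor $\theta$ is the determinant of the quadratic form $Q_\xi(\varphi)=\langle\xi,\det\varphi\rangle$ on $\Hom(E,F)$.
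\end{lem}
\begin{proof}
The formula for $\det F$ follows from $\det E\otimes\det E'\otimes A=\omega$. Choose the frames so that $u_3$ spans $\mc O\subset G_\xi$. The image of $W$ under $G_\xi\to A$ is $E\otimes E'\otimes A$ with $v_1v_2$ replaced by $z^{-1}v_1v_2$. Under $E=E^*\otimes\det E$ this sheaf is $U$. The kernel is Lagrangian, so it is $U^*\otimes\omega$.

The class of the extension is the image of $\xi$ under the map $A^{-1}(-S)\to U^*\otimes U^*\otimes\omega$ that polarizes $\det\colon U\to B$. If $H^1(U)=0$, the cohomology of $W$ is computed by the connecting map $H^0(U)\to H^0(U)^*$. This map is the bilinear form of $Q_\xi$.
\end{proof}

For any pair $(E,F)$ put $U=\sHom(E,F)$, $B=\det F\otimes(\det E)^{-1}$ and $A=B\otimes C^{-1}$. The lemma gives $\lambda(W)=\lambda(U)^2$. With Proposition~\ref{PropTheta} and \eqref{EqKG} we obtain
\begin{equation}\label{EqU}
\lambda(U)^2\approx\mc K_E\mc K_F\,\lambda(A)\lambda(B).
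\end{equation}
This identification does not depend on $\xi$, since an invertible regular function on $V^*$ is constant.

We use \eqref{EqU} to define Hecke operators. Let $\mc Q_n$ be the stack of injective maps $\varphi\colon E\to F$ with $\deg F-\deg E=n$, modulo tensoring both bundles with a line bundle. The divisor $D$ of $s=\det\varphi$ gives a map $\dv\colon\mc Q_n\to X^{(n)}$ to the symmetric power.

Both projections $\mc Q_n\to\Bun$ are projective. They are also smooth, since the obstructions lie in $H^1$ of a torsion sheaf. For $n=1$ the fiber over $F$ is the ruled surface $\mathbb P(F)$ blown up at the points $l_i$. Every $\varphi$ is a composition of $n$ maps of degree one; at $t_i$ this follows from the Bruhat decomposition for the Iwahori subgroup. Hence $\mc Q_n$ has two components, labeled by the parity of $E$.

The tangent complex of $\mc Q_n$ over the stack of pairs $(E,F)$ is $R\Gamma(U)$. That of $X^{(n)}$ over the Picard stack is $R\Gamma(B)$. So the relative canonical bundle of $\dv$ is
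\[\omega_{\dv}=\mc K_E\mc K_F\,\lambda(U)^{-1}\lambda(B).\]
Let $C_D=\bigotimes_{x\in D}C_x$ be the norm of $C$. Multiplication by $s$ gives maps $\mc O\to B$ and $C^{-1}\to A$ with cokernels $B|_D$ and $A|_D$, hence an isomorphism
\begin{equation}\label{EqNorm}
C_D\cong\lambda(B)\lambda(A)^{-1}.
\end{equation}
Combining these with \eqref{EqU}, we get on $\mc Q_n$
\begin{equation}\label{EqHecke}
\mc K_E\mc K_F\approx\omega_{\dv}^2\,C_D^{-1}.
\end{equation}

\begin{defn}
For $D$ disjoint from $S$, the Hecke operator $H_D$ is defined by
\[(H_Df,h)=\int_{\dv^{-1}(D)}f(E)\,h(F)\ \in\abs{C_D}^{-1}.\]
The integral is over the smooth locus of the fiber. For now $f,h\ge0$, and the value $+\infty$ is allowed.
\end{defn}

For a point $x$, \eqref{EqHecke} is an isomorphism of the kind used in \cite{EFK2} and \cite{Kl}. By rigidity, $H_x$ is the Hecke operator of those papers up to a positive factor on each component.

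\section{Basic properties of Hecke operators}
\subsection{Hecke operators are symmetric and multiplicative}
\begin{lem}\label{LemProduct}
The constants in \eqref{EqHecke} can be chosen so that $H_x$ is symmetric and commutes with $T$, and $H_{x_1+\dots+x_n}=H_{x_1}\cdots H_{x_n}$. In particular, the $H_x$ commute.
\end{lem}
\begin{proof}
These are identities between nonnegative kernels, so convergence plays no role. The adjugate $F\to E\otimes B$ of $\varphi$ defines an involution of $\mc Q_1$ that exchanges the two components. We choose \eqref{EqHecke} to be invariant under it, and then $H_x$ is symmetric. The involution $T$ of $\mc Q_1$ commutes with this one. By rigidity it multiplies the identification by a single constant, which is $1$ because $T^2=1$.

Let $\widetilde{\mc Q}_n$ be the stack of chains $E_0\to\dots\to E_n$ of maps of degree one. It is smooth, projective over $\Bun$, and flat over $X^n$. The product of the identifications \eqref{EqHecke} for the steps is
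\[\mc K_{E_0}\mc K_{E_n}\approx\omega_{\widetilde{\mc Q}_n/X^n}^2\,C_D^{-1},\]
and it defines $H_{x_1}\cdots H_{x_n}$.

Consider the open set on which $\dv$ is smooth and $\widetilde{\mc Q}_n\to\mc Q_n\times_{X^{(n)}}X^n$ is an isomorphism. It contains all chains with distinct $x_i\notin S$ and all chains away from $S$ with $E_n/E_0$ cyclic. It also contains the generic points of the divisors $x_i=t_j$. So its complement has codimension at least two, and it is dense in every fiber over $(X\setminus S)^n$. On this set we have a second identification, pulled back from $\mc Q_n$. Their ratio extends to $\widetilde{\mc Q}_n$ and is constant on each component by rigidity. We choose the constants for $\mc Q_n$ so that it equals $1$.
\end{proof}

\subsection{Hecke operators satisfy a quadratic identity}
In a coordinate disc in $X\setminus S$ we trivialize $C$ by $dz$.

\begin{prop}\label{PropQuadratic}
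Let $f,h\in C_c^\infty(M)$ be supported in the same component, and let $\Delta\subset X\setminus S$ be a coordinate disc. Assume that there is no degenerate map $E\to F$ with $E\in\supp f$, $F\in\supp h$ and $B\cong\mc O(x+y)$ for some $x,y\in\Delta$. Then $\Phi(x,y)=(H_xf,H_yh)$ is smooth on $\Delta\times\Delta$, and
\[\partial_\tau\db_\tau\Phi(w+\tau,w-\tau)\big|_{\tau=0}=-2\kappa\,(f,h).\]
The constant $\kappa>0$ depends only on the component.
\end{prop}
\begin{proof}
By Lemma~\ref{LemProduct}, $\Phi(x,y)$ is the integral of $f(E)h(F)$ over $\dv^{-1}(x+y)\subset\mc Q_2$. When $E$, $F$ and $B$ range over compact sets, the lines in $\Hom(E,F)$ form a compact space. By assumption none of them is degenerate. So the integrand is smooth and its support is proper over $\Delta^{(2)}$.

The map $\dv$ is a submersion outside the locus $F=E(w)$. The part of the integrand supported away from this locus contributes a smooth function of $w$ and $\tau^2$. The operator $\partial_\tau\db_\tau$ kills such a function at $\tau=0$.

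Near the locus, trivialize $E$ around $w$ and write $F=(z-w-Y)^{-1}E$ with $Y\in\mathfrak{sl}_2(\CN)$. Then $(E,w,Y)$ are coordinates on $\mc Q_2$, and $\dv$ is given by $w$ and $\tau^2=-\det Y$. For $\chi\in C_c^\infty(\mathfrak{sl}_2(\CN))$, the integral of $\chi$ over $\det Y=-\tau^2$ against $\abs{dY/d\det Y}^2$ is a constant multiple of the smooth function
\[I_\chi(\tau)=\int_{SU(2)}\int_\CN\chi\Big(k\begin{pmatrix}\tau&b\\0&-\tau\end{pmatrix}k^{-1}\Big)\,d^2b\,dk.\]
Indeed, $\int\chi=c\int\abs\tau^2I_\chi(\tau)\,d^2\tau$ by Weyl's integration formula. The Fourier transform of $I_\chi$ is $cI_{\widehat\chi}$, because the annihilator of the nilradical of a Borel subalgebra is that subalgebra. Applying Weyl's formula to $\widehat\chi$ gives Harish-Chandra's limit formula
\[\partial_\tau\db_\tau I_\chi(0)=-c\,\chi(0).\]

It remains to evaluate the integrand at $Y=0$. The locus $F=E(w)$, with $w$ ranging over all of $X$, is a copy of $\Bun\times X$. At its points the tangent space of $\mc Q_2$ over $\Bun$ is $\sHom(E,E)_w\otimes\omega_w^{-1}$, whose determinant is $\omega_w^{-3}C_w^{-1}$. The canonical bundle of $X^{(2)}$ at $2w$ is $\omega_w^3$. So $\omega_{\dv}=\mc K_EC_w$ there. Thus \eqref{EqHecke} restricts to an identification of $\mc K_E^2$ with itself, which is constant on each component by rigidity. In the frame $dz$ the integrand at $Y=0$ is therefore $c\,f(E)h(E)$. Integrating over $E$ finishes the proof.
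\end{proof}

We rescale $H_x$ so that $\kappa=1$ on $M_0$. Suppose that the assumption of the proposition holds for the pairs $(f,f)$, $(f,h)$ and $(h,h)$. A map to a Hilbert space with smooth Gram kernel is smooth, so $x\mapsto H_xf$ and $x\mapsto H_xh$ are smooth on $\Delta$. Comparing $(\partial_x-\partial_y)(\db_x-\db_y)\Phi$ with $(\partial_x+\partial_y)(\db_x+\db_y)\Phi$ on the diagonal gives
\begin{equation}\label{EqQuadratic}
\partial\db\,(H_xf,H_xh)=4\re\,\langle\partial H_xf,\partial H_xh\rangle-2\kappa\,(f,h).
\end{equation}
Here $\langle\cdot,\cdot\rangle$ is the Hermitian product on the complexification of $\mc H$. By (b), the assumption holds for every $\Delta$ when $f$ and $h$ are supported in $M'\cap M_0$.

\subsection{The norm of a Hecke operator}
\begin{prop}\label{PropBound}
We have $\norm{H_x}\le\bh(x)$. For every $f\in\mc H_0$ the map $x\mapsto H_xf$ has locally square-integrable derivatives, and \eqref{EqQuadratic} holds for $h=f$ in the sense of distributions.
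\end{prop}
\begin{proof}
Let $f\in C_c^\infty(M'\cap M_0)$ with $\norm f=1$, and put $\rho(x)=\norm{H_xf}^2$. We have $\abs{\partial\rho}^2\le4\rho\norm{\partial H_xf}^2$. So \eqref{EqQuadratic} gives $\partial\db\log\rho\ge-2/\rho$ wherever $\rho>0$. On the other hand, $\partial\db\log\bh^2=-2/\bh^2$. Hence $v=\log(\rho/\bh^2)$ satisfies
\begin{equation}\label{EqMax}
\bh^2\,\partial\db v\ge2-2e^{-v}.
\end{equation}

We claim that $v$ is bounded above. This only needs checking near a marked point $z=0$, where $\bh$ is comparable to $\log(1/\abs z)$ in the frame $dz/z$. The maps $\varphi\in\mc Q_1$ with $E\in\supp f$ form a compact set, and by (a) their targets $F$ are stable. So $f(E)$ is smooth with compact support on the Hausdorff orbifold of maps with stable target. The half-density $H_xf$ is its integral along the fibers of $\varphi\mapsto(F,x)$. These fibers are smooth, except for one node with local equation $ab=z$ over the marked point. The integral of $\abs{da/a}^2$ over a bounded part of $ab=z$ is $O(\log(1/\abs z))$. Hence $\norm{H_xf}=O(\log(1/\abs z))$ in the frame $dz/z$, which proves the claim.

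Let $p\ge0$ be a smooth function on $X\setminus S$ equal to $\log\log(1/\abs z)$ near the marked points. Then $\bh^2\partial\db p$ is bounded. For $\eps>0$ the function $v-\eps p$ attains its maximum, and \eqref{EqMax} shows that $v\le O(\eps)$ at that point. Letting $\eps\to0$, we get $v\le0$. Since $H_x$ has a nonnegative kernel, Fatou's lemma extends the bound $\norm{H_xf}\le\bh(x)\norm f$ to all of $\mc H_0$. It holds on $\mc H_1$ because $H_x$ is symmetric and exchanges $\mc H_0$ and $\mc H_1$.

Integrate \eqref{EqQuadratic} with $h=f$ against a test function $\eta\ge0$, and move $\partial\db$ to $\eta$. We get $\int\eta\norm{\partial H_xf}^2\le c_\eta\norm f^2$. The second assertion now follows by density.
\end{proof}

Let $\mc A$ be the von Neumann algebra generated by $T$ and all $H_x$. It is commutative. Since $x\mapsto H_xf$ is smooth for a dense set of $f\in\mc H_0$, the family $H_x$ is weakly continuous.

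\section{Computation of the multiplication kernel}
\subsection{The kernel is a Fourier transform of Hecke operators}
Let $m=g-1$ or $m=g$. Let $A$ be a generic line bundle of degree $m$, and put $n=\deg B=\gamma+m$. Then $H^1(A)=H^1(B)=0$ and $\dim V\ge\gamma$. A generic divisor in $\abs B$ is reduced and disjoint from $S$. The map $(A,\xi)\mapsto G_\xi$ is a submersion at such $A$, because its relative tangent complex, modulo the scaling of $\xi$, is $R\Gamma(A)$.

For $s\in V$ with divisor $D$, let $H(s)$ be $H_D$, viewed by means of \eqref{EqNorm} as an operator with values in the line $\abs{\lambda(A)\lambda(B)^{-1}}$. Rescaling $s$ by $t$ rescales \eqref{EqNorm} by $t^\gamma$, so $H(ts)=\abs t^{-\gamma}H(s)$. The section $\bh$ grows logarithmically at $S$. So Lemma~\ref{LemProduct} and Proposition~\ref{PropBound} give, for every $\eps>0$,
\begin{equation}\label{EqGrowth}
\norm{H(s)}\le c_\eps\abs s^{-\gamma}\prod_{i=1}^N\Big(\frac{\abs s}{\abs{s(t_i)}}\Big)^{\eps},
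\end{equation}
locally uniformly in $A$. Thus $\norm{H(s)}$ is locally integrable and tempered on $V$, and square-integrable on its unit sphere.

The Haar measure $ds$ on $V$ takes values in $\abs{\lambda(B)}^2$. Hence the Fourier transform of $H(s)$ takes values in $\abs{\lambda(A)\lambda(B)}=\abs{\mc K_{G_\xi}}$, as does $K_{G_\xi}$. For a Schwartz function $\alpha$ on $V^*$ put $\widehat\alpha(s)=\int\alpha(\xi)e^{i\re\langle\xi,s\rangle}d\xi$.

\begin{thr}\label{ThrFourier}
For a suitable ratio of the two constants in $K$, there are constants $c_m>0$ such that for generic $A$, all $f,h\in\mc H$ and all Schwartz functions $\alpha$,
\begin{equation}\label{EqFourier}
\int_{V^*}\alpha(\xi)\,(K_{G_\xi}f,h)\,d\xi=c_m\int_V\widehat\alpha(s)\,(TH(s)f,h)\,ds.
\end{equation}
All integrals converge absolutely.
\end{thr}
\begin{proof}
We may assume that $\alpha,f,h\ge0$ and that each of $f,h$ is supported in one component. Let $P$ be the space of pairs $(E,F)$ with $\det F\cong\det E\otimes B$ lying over these components, where $F$ corresponds to $T(E')$ and $E'$ is the argument of $h$. If $P$ is empty, both sides vanish. Otherwise, by Lemma~\ref{LemFiltration}, $P$ is the connected cover over which we sum in \eqref{EqKernel}.

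By Proposition~\ref{PropTheta}, $\theta$ is not identically zero on $P$ for generic $(A,\xi)$. As $U$ is a quotient of $W$, we have $H^1(U)=0$ on a dense open subset of $P$. There $\Hom(E,F)$ has dimension $2m+N>0$, and $\abs\theta=c\abs{\det Q_\xi}$.

By \eqref{EqU}, the Haar measure $d\varphi$ on $\Hom(E,F)$ takes values in $\abs{\mc K_E\mc K_F\lambda(A)\lambda(B)}$. So $f(E)\,(Th)(F)\,d\varphi$ is a measure on the total space of the vector bundle $\Hom(E,F)$ over $P$, with values in $\abs{\lambda(A)\lambda(B)}$.

A generic $\varphi$ is injective, since some $Q_\xi$ is nondegenerate. An injective $\varphi$, up to sign, is the same as a point of $\mc Q_n$ together with a section $s\in V$ having the same divisor. The components of $\mc Q_n$ are irreducible, so for generic $A$ the sets that we have discarded have measure zero. The identification \eqref{EqHecke} was obtained from \eqref{EqU} by dividing $d\varphi$ by $ds$. Therefore, for every measurable $\Psi\ge0$ on $V$,
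\begin{equation}\label{EqPush}
\int_Pf(E)\,(Th)(F)\int_{\Hom(E,F)}\Psi(\det\varphi)\,d\varphi=c\int_V\Psi(s)\,(H(s)f,Th)\,ds.
\end{equation}
By rigidity $c$ depends only on $m$ and on the components. By \eqref{EqGrowth} both sides are finite for $\Psi=\abs{\widehat\alpha}$. Hence \eqref{EqPush} also holds for $\Psi=\widehat\alpha$. Moreover, the inner integral converges absolutely for almost all $(E,F)$ with $f(E)(Th)(F)\ne0$.

Fix such a pair and a Hermitian norm on $\Hom(E,F)$. In a suitable orthonormal basis $Q_\xi(\varphi)=\sum a_j\varphi_j^2$ with $a_j=a_j(\xi)\ge0$. For $\delta>0$ we have
\[\int_\CN e^{-\delta\abs z^2+ia\re z^2}d^2z=\frac{\pi}{\sqrt{\delta^2+a^2}}.\]
By Fubini's theorem,
\[\int\widehat\alpha(\det\varphi)\,e^{-\delta\abs\varphi^2}d\varphi=\int_{V^*}\alpha(\xi)\prod_j\frac{\pi}{\sqrt{\delta^2+a_j(\xi)^2}}\,d\xi.\]
Let $\delta\to0$, using dominated convergence on the left and monotone convergence on the right. We get
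\[\int\widehat\alpha(\det\varphi)\,d\varphi=c\int_{V^*}\frac{\alpha(\xi)\,d\xi}{\abs{\det Q_\xi}}.\]
Substituting this in \eqref{EqPush} proves \eqref{EqFourier}, with a constant that may depend on the parity of $f$.

If $m$ is odd, the two parities are exchanged by swapping $f$ and $h$. Both sides are symmetric and not identically zero, so the two constants agree. If $m$ is even, the two cases involve the components $(0,0,0)$ and $(1,1,0)$ of $K$. We make the constants agree by choosing the ratio.
\end{proof}

Let $M''\subset M$ be a dense open set covered by the bundles $G_\xi$ with $A$ generic of degree $g-1$ or $g$. By a \emph{test function} we now mean an element $a\in C_c^\infty(M'')$. Let $K_a$ be the operator with kernel $\int_MK(\cdot,\cdot,G)a(G)$.

\begin{cor}\label{CorKa}
For a test function $a$, the operator $K_a$ is bounded and symmetric, and it belongs to $\mc A$. It is a finite sum of absolutely convergent integrals
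\begin{equation}\label{EqKa}
c_m\int dA\int_V\widehat\alpha(A,s)\,TH(s)\,ds.
\end{equation}
\end{cor}
\begin{proof}
Trivialize the family of spaces $V$ locally over $\Pic^m(X)$. Since $(A,\xi)\mapsto G_\xi$ is a submersion, $a$ is a finite sum of pushforwards of smooth compactly supported $\alpha(A,\xi)\,dA\,d\xi$. Now apply Theorem~\ref{ThrFourier} and \eqref{EqGrowth}.
\end{proof}

\subsection{The Plancherel formula}
Let $M_*$ be the component of $M$ with the parity of $g-1$. For $D=x_1+\dots+x_d$ put $q(D)=\det(q_i(x_j))$. This is a section of $\omega_{X^{(d)}}\otimes C_D$. Sections of this bundle are the antisymmetric sections of $(\omega\otimes C)^{\boxtimes d}$, so they are all proportional to $q$. Expanding the determinants gives
\begin{equation}\label{EqGram}
\int_{X^{(d)}}\prod_{j=1}^d\beta(x_j)^2\,\abs{q(D)}^2=L(\beta).
\end{equation}
The number $L(\bh)$ is finite, since near a marked point the entries of its matrix are bounded by integrals of $\log^2\abs z$.

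\begin{prop}\label{PropPlancherel}
There is a constant $c>0$ such that for all $f\in\mc H$
\[\int_{G\in M_*}\norm{K_Gf}^2=c\int_{X^{(d)}}\norm{H_Df}^2\abs{q(D)}^2\le c\,L(\bh)\norm f^2.\]
\end{prop}
\begin{proof}
Take $m=g-1$, so that $n=d$ and $\dim V=\gamma$. The $\mc H$-valued function $TH(s)f$ is homogeneous of degree $-\gamma$ on $V\cong\mathbb R^{2\gamma}$ and square-integrable on the sphere. For a spherical harmonic $Y$ of degree $k$, the unitary Fourier transform sends $\abs s^{-\gamma}Y(s/\abs s)$ to $i^k\abs\xi^{-\gamma}Y(\xi/\abs\xi)$ \cite[Chapter III, \S3.3]{St}. So it preserves homogeneity of degree $-\gamma$ and the $L^2$-norm on the sphere. By Theorem~\ref{ThrFourier}, applied to a countable dense set of $h$, we have $K_{G_\xi}f\in\mc H$ for almost all $\xi$, and
\begin{equation}\label{EqSphere}
\int_{\mathbb P(V^*)}\norm{K_{G_\xi}f}^2=c\int_{\mathbb P(V)}\norm{H(s)f}^2.
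\end{equation}
Both sides lie in $\abs{\lambda(A)}^2$. Let $\theta_A\in\lambda(A)^{-1}$ be the canonical section on $\Pic^{g-1}(X)$. Multiply \eqref{EqSphere} by $\abs{\theta_A}^2$ and integrate over $A$ with respect to the Haar measure.

The pairs $(A,[\xi])$ form a variety of dimension $g+\gamma-1=d$. Its rational map to $M_*$ has relative tangent complex $R\Gamma(A)$. So this map is dominant and generically finite, and its Jacobian is $\theta_A$. The left side becomes the degree of the map times $\int_{M_*}\norm{K_Gf}^2$.

The pairs $(A,[s])$ form $X^{(d)}$, whose canonical bundle is $\lambda(B)^{-1}$. By \eqref{EqNorm}, $\theta_A$ is a nonzero holomorphic section of $\omega_{X^{(d)}}\otimes C_D$, hence a multiple of $q$. This gives the right side. The inequality follows from Proposition~\ref{PropBound} and \eqref{EqGram}.
\end{proof}

\section{Properties of the multiplication kernel}
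\subsection{There is a basis of eigenfunctions}
\begin{prop}\label{PropBasis}
The space $\mc H$ has an orthonormal basis $e_k$ of eigenvectors of $\mc A$. The even and odd parts of $e_k$ have equal norms. The eigenvalues $\beta_k(x)$ of $H_x$ are smooth and satisfy
\begin{equation}\label{EqLiouville}
\beta\,\partial\db\beta-\abs{\partial\beta}^2=-1.
\end{equation}
\end{prop}
\begin{proof}
Let $\Pi$ be the projection onto $L^2(M_*)$ and let $a$ be a test function. By the symmetry of $K$, the kernel of $\Pi K_a$ is $(G,F)\mapsto(K_Ga)(F)$. Proposition~\ref{PropPlancherel} shows that $\Pi K_a$ is Hilbert--Schmidt. The operator $H_x$ commutes with $K_a$ and changes the parity, so
\[K_aH_x=\Pi K_aH_x+H_x\Pi K_a.\]
Hence $K_aH_x$ is a compact self-adjoint element of $\mc A$.

Let $\mc N=\bigcap_x\ker H_x$. Suppose that all operators $K_aH_x$ kill $h$. Then $K_GH_xh=0$ for almost all $G\in M_*$. By Proposition~\ref{PropPlancherel}, $H_DH_xh=0$ for almost all $D$. Weak continuity, used in one point of $D$ at a time, gives $H_x^{d+1}h=0$, so $h\in\mc N$. Therefore $\mc N^\perp$ is the sum of finite-dimensional joint eigenspaces of the operators $K_aH_x$. Since $\mc A$ is commutative, $\mc N^\perp$ has an orthonormal basis $e_k$ of eigenvectors of $\mc A$, and $\beta_k\not\equiv0$.

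Changing the sign of the odd part of $e_k$ gives an eigenvector with eigenvalue $-\beta_k$, which is orthogonal to $e_k$. So the two parts have equal norms. The formula $\beta_k(x)(e_k,f)=(e_k,H_xf)$ with $f\in C_c^\infty(M'\cap M_0)$ shows that $\beta_k$ is smooth. Apply Proposition~\ref{PropBound} to the even part of $e_k$. We get $\partial\db\beta_k^2=4\abs{\partial\beta_k}^2-2$, which is \eqref{EqLiouville}. Applied to an even element of $\mc N$, the same proposition shows that this element is zero.

It remains to show that $\mc N\cap\mc H_1=0$. Let $E,F\in M'\cap M_1$. By (b), a degenerate map $E\to F$ with $\deg B=2$ can only exist if $(g,N)=(2,0)$, $\sigma(L_1)=\sigma(L_2)=1$ and $E/L_1\cong L_2$. In that case
\[B\cong L_1^{-1}(E/L_1)\otimes L_2^{-1}(F/L_2)\]
belongs to a finite set. So for all but finitely many $w$ there is no such map with $B=\mc O(2w)$. The same is true for the pairs $(E,E)$ and $(F,F)$. The existence of a degenerate map is a closed condition. Hence \eqref{EqQuadratic} holds near some $w$ for all smooth $f,h$ supported close to $E,F$.

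Let $R$ be the projection onto $\mc N^\perp$. Expand $H_xf$, $H_xh$ and their derivatives in the basis $e_k$, and use \eqref{EqLiouville}. Then \eqref{EqQuadratic} becomes $(Rf,h)=\kappa(f,h)$. By a partition of unity this holds for all $f,h\in C_c^\infty(M'\cap M_1)$. So the projection $R$ acts on $\mc H_1$ as the positive scalar $\kappa$, which forces $R=1$.
\end{proof}

\begin{rem}\label{RemOper}
Differentiating \eqref{EqLiouville} gives $\beta\,\partial^2\db\beta=\partial^2\beta\,\db\beta$, and $\beta$, $\db\beta$ have no common zeros. So $\partial^2\beta=u\beta$ with $u$ holomorphic. The real single-valued solution $\beta$ is an invariant Hermitian form of signature $(1,1)$ for the oper $\partial^2-u$. Hence this oper has real monodromy, in agreement with \cite{EFK2}.
\end{rem}

\subsection{The product formula holds}
We prove parts 1--3 of Theorem~\ref{ThrMain}. By Corollary~\ref{CorKa}, $K_ae_k=\mu_k(a)e_k$ for a linear functional $\mu_k$ on test functions. Since $K$ is symmetric, $K_ab=K_ba$ for test functions $a,b$. Pairing with $e_k$ gives
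\[\mu_k(a)\,(b,e_k)=\mu_k(b)\,(a,e_k).\]
Hence $\mu_k(a)=(a,\psi_k)$, where $\psi_k=\nu_ke_k$ for a real number $\nu_k$.

It follows that $K_Ge_k=\psi_k(G)e_k$ for almost all $G\in M_*$. Apply Proposition~\ref{PropPlancherel} to $f=e_k$. Half of the squared norm of $e_k$ lies on $M_*$, so \eqref{EqGram} gives
\[\tfrac12\nu_k^2=c\,L(\beta_k).\]
The right side is positive, because $\beta_k\ne0$ on an open set. The constant does not depend on $k$. We fix the remaining constant in $K$ so that
\[\norm{\psi_k}^2=\nu_k^2=L(\beta_k).\]
Thus the $\psi_k$ form an orthogonal basis.

By \eqref{EqKa}, the functional $\mu_k$ is determined by $\beta_k$ and by the eigenvalue $\pm1$ of $T$. If $\beta_k=\beta_l$, then $\mu_k=\pm\mu_l$, so $\psi_k=\pm\psi_l$ and $k=l$.

For a test function $a$, the half-density $\Theta a$ is the kernel of $K_a$. Therefore
\begin{equation}\label{EqTheta}
\Theta a=\sum_k(a,\psi_k)\,e_k\otimes e_k,\qquad\norm{\Theta a}^2=\sum_kL(\beta_k)(a,e_k)^2\le L(\bh)\norm a^2.
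\end{equation}
The inequality holds because $\abs{\beta_k}\le\bh$. Since $K\ge0$, Fatou's lemma extends it to all nonnegative $a\in\mc H$. So for every $a\in\mc H$ the integral $\Theta a$ converges absolutely almost everywhere, $\Theta$ is bounded, and \eqref{EqTheta} remains true.

Taking $a=\psi_k$ gives $\Theta\psi_k=\nu_k^2\,e_k\otimes e_k=\psi_k\otimes\psi_k$, which is \eqref{EqProduct}. Formula \eqref{EqExpansion} is a restatement of \eqref{EqTheta}. This proves parts 1 and 2.

By \eqref{EqTheta},
\[f*h=\sum_k(f,e_k)(h,e_k)\,\psi_k,\]
so the product is commutative and associative. Let $f_1,\dots,f_4\ge0$ be in $\mc H$. By Tonelli's theorem, the integral in part 3, paired with $f_1\otimes\dots\otimes f_4$, equals
\[(f_1*f_2,\,f_3*f_4)=\sum_kL(\beta_k)\prod_{i=1}^4(f_i,e_k).\]
This is finite and symmetric in the $f_i$, which proves part 3.

\subsection{The hyperbolic eigenfunction dominates the others}
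We prove part 4. Take an everywhere positive $a\in\mc H$. The operator with kernel $\Theta a$ is Hilbert--Schmidt and symmetric, and its kernel is positive almost everywhere on $M\times M$. By the Perron--Frobenius theorem for such operators \cite[Theorem XIII.43]{RS}, its largest eigenvalue is positive and simple, and has a positive eigenfunction. By \eqref{EqTheta} this eigenfunction is proportional to one of the $e_k$, which we number $e_0$. The eigenvalue is $(a,\psi_0)$, so $\psi_0>0$.

The kernel of $H_x$ is nonnegative and nonzero, so $\beta_0>0$ everywhere. By \eqref{EqLiouville}, the metric $4\beta_0^{-2}\abs{dz}^2$ has curvature $-1$. Ahlfors' lemma \cite{Ah} says that such a metric is at most the complete hyperbolic one, that is, $\beta_0\ge\bh$. With Proposition~\ref{PropBound} this gives $\beta_0=\bh$.

By \eqref{EqProduct} and the symmetry of $K$, for almost every $G$ we have
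\[K_G\psi_k=\psi_k(G)\,\psi_k\quad\text{for all }k.\]
The operator $K_G$ has a symmetric nonnegative kernel and the positive eigenfunction $\psi_0$. By the Schur test it is bounded, with norm $\psi_0(G)$. Hence all its eigenvalues satisfy $\abs{\psi_k(G)}\le\psi_0(G)$. This completes the proof of Theorem~\ref{ThrMain}.\qed

\begin{rem}
For almost all $E,F$, the density $K(E,F,G)\psi_0(G)/\psi_0(E)\psi_0(F)$ is a probability measure in $G$. These measures define a commutative and associative random addition of $\PGL_2$-bundles. The ratios $\psi_k/\psi_0$ are characters of this addition, and they are bounded by $1$.
\end{rem}

\begin{thebibliography}{EFK4}
\bibitem[Ah]{Ah} L. Ahlfors, An extension of Schwarz's lemma, Trans. Amer. Math. Soc. 43 (1938), 359--364.
\bibitem[AT]{AT} F. Ambrosino, J. Teschner, Analytic Langlands correspondence from SoV, arXiv:2510.06991.
\bibitem[Dr]{Dr} V. Drinfeld, Two-dimensional $\ell$-adic representations of the fundamental group of a curve over a finite field and automorphic forms on $GL(2)$, Amer. J. Math. 105 (1983), 85--114.
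\bibitem[EG]{EG} D. Edidin, W. Graham, Riemann--Roch for equivariant Chow groups, Duke Math. J. 102 (2000), 567--594.
\bibitem[EFK1]{EFK1} P. Etingof, E. Frenkel, D. Kazhdan, An analytic version of the Langlands correspondence for complex curves, arXiv:1908.09677.
\bibitem[EFK2]{EFK2} P. Etingof, E. Frenkel, D. Kazhdan, Hecke operators and analytic Langlands correspondence for curves over local fields, Duke Math. J. 172 (2023), 2015--2071.
\bibitem[EFK3]{EFK3} P. Etingof, E. Frenkel, D. Kazhdan, Analytic Langlands correspondence for $PGL_2$ on $\Pone$ with parabolic structures over local fields, arXiv:2106.05243.
\bibitem[EFK4]{EFK4} P. Etingof, E. Frenkel, D. Kazhdan, A general framework for the analytic Langlands correspondence, arXiv:2311.03743.
\bibitem[Ga]{Ga} D. Gaiotto, Vertex algebra constructions for (analytic) geometric Langlands in genus zero, arXiv:2110.02255.
\bibitem[GW]{GW} D. Gaiotto, E. Witten, Gauge theory and the analytic form of the geometric Langlands program, arXiv:2107.01732.
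\bibitem[Kl]{Kl} D. Klyuev, Analytic Langlands correspondence for $\PGL_2(\CN)$ on a genus one curve with parabolic structures, arXiv:2311.13030.
\bibitem[KR]{KR} D. Klyuev, S. Raman, Multiplication kernels for the analytic Langlands program in genus zero, arXiv:2212.06932.
\bibitem[Ko]{Ko} M. Kontsevich, Notes on motives in finite characteristic, in: Algebra, Arithmetic, and Geometry, Vol. II, Progr. Math. 270, Birkh\"auser, 2009.
\bibitem[KO]{KO} M. Kontsevich, A. Odesskii, Multiplication kernels, arXiv:2105.04238.
\bibitem[RS]{RS} M. Reed, B. Simon, Methods of Modern Mathematical Physics IV, Academic Press, 1978.
\bibitem[Sh]{Sh} H. Shimizu, Theta series and automorphic forms on $GL_2$, J. Math. Soc. Japan 24 (1972), 638--683.
\bibitem[Sk]{Sk} E. Sklyanin, Separation of variables in the Gaudin model, J. Soviet Math. 47 (1989), 2473--2488.
\bibitem[St]{St} E. Stein, Singular Integrals and Differentiability Properties of Functions, Princeton University Press, 1970.
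\end{thebibliography}
\end{document}
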